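# Self-similar Euler blow-up in three dimensions requires similarity exponent at least 1/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $C^1$ self-similar profile of the three-dimensional incompressible Euler equations with sublinear growth and similarity exponent $0<\gamma<1/2$ is constant. In the range $2/5<\gamma<1/2$ this was known only under additional hypotheses, such as axisymmetry, an outgoing condition on the particle paths, or fast decay of the vorticity. We need none of these. The result follows from a local theorem in which the threshold $1/2$ is sharp. As consequences, there is no nonzero finite-energy profile with bounded vorticity for any $\gamma>0$, and no Euler or Navier–Stokes solution is asymptotic to a nonconstant sublinear $C^1$ profile with $\gamma<1/2$.

## 1. Introduction

A self-similar solution of the incompressible Euler equations, singular at time $0$, has the form
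$$u(x,t)=(-t)^{\gamma-1}\,U\!\left(\frac{x}{(-t)^\gamma}\right),\qquad t<0,\quad\gamma>0 .$$
The function $U$ solves
$$(1-\gamma)U+\big((\gamma y+U)\cdot\nabla\big)U+\nabla P=0,\qquad \operatorname{div}U=0. \tag{1}$$
A *profile* on a closed set $D\subset\mathbb R^3$ is a field $U\in C^1(\mathbb R^3;\mathbb R^3)$ that satisfies (1) on $D$ for some $P\in C^1(\mathbb R^3)$. Here $C^1$ implies no global bounds. We write $\Omega=\operatorname{curl}U$. A constant profile describes a fluid at rest, seen from an accelerating frame.

In similarity variables, a viscosity $\nu$ becomes $\nu(-t)^{1-2\gamma}$. Thus $\gamma<1/2$ is exactly the range in which one could hope to turn a self-similar Euler singularity into a Navier–Stokes singularity by treating viscosity as a perturbation. Whether nontrivial profiles exist in this range is the central question of [8].

### Previous results

* Chae [3] excluded profiles with bounded gradient whose vorticity is nonzero and lies in $L^q$ for all small $q>0$. Chae and Shvydkoy [5] needed only one $q<3\gamma$, provided the strain vanishes at infinity. Both conditions miss the natural decay $|\Omega|\sim|y|^{-1/\gamma}$.
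* Chae and Shvydkoy [5] also excluded $U\in L^p$, $p\ge3$, when $\gamma<2/5$ or $\gamma\ge p/(p+3)$. For $p=3$ this leaves $2/5\le\gamma<1/2$.
* Chae and Wolf [6, 7] treated the energy-conserving exponent $\gamma=2/5$, and sublinear profiles with $\gamma\le2/5$. Their results also cover discretely self-similar solutions.
* Constantin, Ignatova and Vicol [8] proved $\gamma\ge1/2$ for nontrivial smooth profiles with a local outgoing property, and for nontrivial axisymmetric $C^2$ profiles, assuming the natural far-field bounds. In [9, Proposition 6.1] they extended the axisymmetric result to continuous sublinear profiles with $\Omega_\theta$ locally Hölder and $\Omega_\theta/r$ locally bounded.

Some restriction on $\gamma$ is necessary: nontrivial sublinear $C^{1,\alpha}$ profiles exist for certain larger exponents [10, 16].

### New results

Our only hypothesis at infinity is
$$\liminf_{R\to\infty}\ \frac1R\max_{y\in D,\ |y|=R}|U(y)|=0. \tag{2}$$

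**Theorem 1.** *Let $0<\gamma<1/2$. Every profile on $D=\mathbb R^3$ satisfying (2) is constant. The same holds on $D=\{y_3\ge0\}$ under the boundary condition $U_3=0$ on $\{y_3=0\}$.*

No symmetry is assumed. Nothing is assumed about the stagnation points of $\gamma y+U$, or about $\nabla U$ or $P$ at infinity. Theorem 1 follows from a local statement.

**Theorem 2.** *Let $0<\gamma<1/2$, and let $U$ be a profile on a compact convex set $K\subset\mathbb R^3$ with nonempty interior. Suppose that*
$$(\gamma y+U(y))\cdot n\ge0 \tag{3}$$
*for every $y\in\partial K$ and every outward normal $n$ of a supporting plane at $y$. Then $\Omega=0$ on $K$.*

Theorem 2 fails for every $\gamma\ge1/2$. Indeed,
$$U=\big(-\tfrac12y_1-y_2,\ y_1-\tfrac12y_2,\ y_3\big),\qquad P=\tfrac58(y_1^2+y_2^2)-y_3^2$$
solve (1) for all $\gamma$, with $\Omega=(0,0,2)$. Moreover
$$(\gamma y+U)\cdot y=(\gamma-\tfrac12)(y_1^2+y_2^2)+(\gamma+1)y_3^2,$$
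so (3) holds on the unit ball when $\gamma\ge1/2$.

The first corollary closes, under (2), the range left open in [5] for $L^3$ profiles. It is an inviscid counterpart of the theorem of Nečas, Růžička and Šverák [14].

**Corollary 3.** *Let $\gamma>0$ be arbitrary. A profile on $\mathbb R^3$ that lies in $L^3$ and satisfies (2) is zero. In particular, a profile with $U\in L^2$ and $\Omega\in L^\infty$ is zero.*

The second corollary concerns solutions that are only locally and asymptotically self-similar. Let $\ell:(0,1)\to(0,\infty)$ be continuous, with
$$\ell(\lambda\theta)/\ell(\lambda)\to\theta^\gamma\quad\text{as }\lambda\downarrow0,\ \text{locally uniformly in }\theta>0. \tag{4}$$
Examples are $\ell(\lambda)=\lambda^\gamma|\log\lambda|^a$ with $a\in\mathbb R$.

**Corollary 4.** *Let $0<\gamma<1/2$, $\nu\ge0$, and let $f$ be bounded. Let $u\in L^2_{\rm loc}$ be a distributional solution of*
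$$\partial_tu+\operatorname{div}(u\otimes u)+\nabla p=\nu\Delta u+f,\qquad\operatorname{div}u=0$$
*in $\{|x|<1\}\times(-1,0)$. Suppose that*
$$U_\lambda:=\frac{\lambda}{\ell(\lambda)}\,u\big(\ell(\lambda)\,\cdot\,,-\lambda\big)\longrightarrow U\quad\text{in }L^2_{\rm loc}(\mathbb R^3)\text{ as }\lambda\downarrow0,$$
*where $U\in C^1$ satisfies (2). Then $U$ is constant.*

Section 5 treats $C^\infty$ profiles in every dimension and gives a necessary condition for discretely self-similar blow-up.

### The idea

We start from Chae's argument for non-resistive magnetohydrodynamics [4], which builds on [3]. A field frozen into the fluid can change only as fast as the flow map deforms. Self-similarity prescribes how fast the field must change. If the prescribed rate exceeds the available deformation, the field vanishes.

Chae bounds the deformation by $\exp\int\|\nabla u\|_\infty\,dt$. He then makes the prescribed rate arbitrarily large by measuring the field in $L^q$ with $q\downarrow0$. This step is what requires fast decay.

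We make the same comparison for the flux of vorticity. The prescribed growth is $e^{(1-2\gamma)t}$ in backward similarity time $t$. Instead of increasing this rate, we prove that the deformation is only $e^{o(t)}$ along almost every path. The difficulty is that the stagnation set may be infinite and degenerate, and paths need not converge. Section 2 overcomes this using the dimension and the contraction of volume that incompressibility produces in backward similarity time.

## 2. Almost every path has subexponential deformation

Let $W$ be a compactly supported $C^1$ vector field on $\mathbb R^3$. Its flow $\phi_t$ consists of $C^1$ diffeomorphisms. Let $\Lambda(x)$ be the set of limit points of $\phi_t(x)$ as $t\to+\infty$. This set is nonempty, compact, connected and invariant, and $\operatorname{dist}(\phi_t(x),\Lambda(x))\to0$.

**Proposition 5.** *Let $G$ be the set of $x$ such that $W=0$ and $\operatorname{div}W<0$ at every point of $\Lambda(x)$. Then, for all $x\in G$ outside a Lebesgue null set,*
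$$\limsup_{t\to\infty}\frac1t\log\|D\phi_t(x)\|\le0. \tag{5}$$

Call a zero $z$ of $W$ *unstable* if $DW(z)$ has an eigenvalue with positive real part. The proof uses three lemmas.

**Lemma 6.** *If $x\in G$ and $\Lambda(x)$ contains no unstable zero, then (5) holds.*

*Proof.* Fix $\varepsilon>0$. For $z\in\Lambda(x)$ we have $D\phi_t(z)=e^{tDW(z)}$, and all eigenvalues of $DW(z)$ have nonpositive real part. Hence there is $T_z\ge1$ such that
$$\|D\phi_{T_z}(y)\|<e^{\varepsilon T_z}$$
at $y=z$. By continuity, this holds for all $y$ in an open neighbourhood $O_z$ of $z$.

Cover $\Lambda(x)$ by finitely many of these neighbourhoods, $O_1,\dots,O_J$, with corresponding times $T_1,\dots,T_J$. There is $t_0$ such that $\phi_t(x)\in\bigcup_jO_j$ for all $t\ge t_0$. Given $t_k$, choose $j$ with $\phi_{t_k}(x)\in O_j$ and set $t_{k+1}=t_k+T_j$. Then $t_k\to\infty$. For $t_k\le t\le t_{k+1}$, the chain rule and Gronwall's inequality give
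$$\|D\phi_t(x)\|\le e^{\|DW\|_\infty\max_jT_j}\;e^{\varepsilon(t_k-t_0)}\;\|D\phi_{t_0}(x)\|.$$
Since $\varepsilon$ is arbitrary, (5) follows. ∎

The next lemma is usually deduced from the centre-stable manifold theorem; see [15] for the covering argument with non-isolated zeros. We give a direct proof.

**Lemma 7.** *The set of $x$ for which $\phi_t(x)$ converges to an unstable zero is a null set.*

*Proof.* Let $z$ be an unstable zero and $A=DW(z)$. Choose $\beta,\varepsilon>0$ and an $A$-invariant splitting $\mathbb R^3=E_+\oplus E_-$, with $E_+\ne\{0\}$, such that the eigenvalues on $E_+$ have real part greater than $\beta+\varepsilon$ and those on $E_-$ have real part less than $\beta-\varepsilon$. We allow $E_-=\{0\}$.

By the real Jordan form, there is an inner product for which $E_+\perp E_-$ and
$$\langle Av,v\rangle\ge(\beta+\varepsilon)|v|^2\ \text{ on }E_+,\qquad\langle Av,v\rangle\le(\beta-\varepsilon)|v|^2\ \text{ on }E_-.$$
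In the associated norm, let $B_z$ be a closed ball about $z$ on which $\|DW-A\|\le\varepsilon$. Define the closed set
$$M_z=\{y:\ \phi_t(y)\in B_z\text{ for all }t\ge0\}.$$

Take $y,y'\in M_z$ and write $d(t)=\phi_t(y)-\phi_t(y')=d_++d_-$ with $d_\pm\in E_\pm$. Since $B_z$ is convex, $|\dot d-Ad|\le\varepsilon|d|$. Thus $q=|d_+|^2-|d_-|^2$ satisfies
$$\tfrac12\dot q=\langle\dot d,d_+-d_-\rangle\ge(\beta+\varepsilon)|d_+|^2-(\beta-\varepsilon)|d_-|^2-\varepsilon|d|^2=\beta q.$$
As $q$ is bounded for $t\ge0$, we must have $q(0)\le0$. Therefore $M_z$ meets each translate of $E_+$ in at most one point. By Fubini's theorem, $M_z$ is null.

By Lindelöf's theorem, the interiors of countably many balls $B_{z_j}$ cover all unstable zeros. If $\phi_t(x)$ converges to an unstable zero, then $x\in\phi_{-k}(M_{z_j})$ for some $j$ and some integer $k\ge0$. These countably many sets are null, because $C^1$ diffeomorphisms preserve null sets. ∎

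The third lemma uses the dimension. It is related to the convergence theorems for normally hyperbolic sets of equilibria of Aulbach [1], Hale and Raugel [12], and Brunovský and Poláčik [2]. The proof below is self-contained.

**Lemma 8.** *If $x\in G$ and $\Lambda(x)$ contains an unstable zero $z$, then $\Lambda(x)=\{z\}$.*

*Proof.* Write $\Lambda=\Lambda(x)$ and $A=DW(z)$, and suppose that $\Lambda\ne\{z\}$.

*Step 1: the spectrum of $A$.* Since $\Lambda$ is connected, $z$ is not an isolated zero of $W$. By the inverse function theorem, $0$ is an eigenvalue of $A$. A second eigenvalue has positive real part. Since $\operatorname{tr}A<0$, the third has negative real part. The three real parts are distinct, so all eigenvalues are real.

After an affine change of variables we have coordinates $y=(y_0,y_+,y_-)$ in which
$$z=0,\qquad A=\operatorname{diag}(0,a,-b),\qquad a,b>0.$$
We use the Euclidean norm in these coordinates. Let $m=\min(a,b)$, and let $B$ be a closed ball about $z$ on which $\|DW-A\|\le m/10$.

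Suppose that $y,y^*\in B$, that $W(y^*)=0$, and that $y_0=y_0^*$. Then
$$|W(y)-A(y-y^*)|\le\tfrac m{10}|y-y^*|.$$
The vector $A(y-y^*)$ has vanishing $0$-component and norm at least $m|y-y^*|$. Hence
$$|W(y)|\ge\tfrac{9m}{10}|y-y^*|,\qquad |W_0(y)|\le\tfrac m{10}|y-y^*|\le\tfrac19|W(y)|. \tag{6}$$
In particular, distinct zeros in $B$ have distinct $0$-coordinates.

*Step 2: a ball on which $W_0$ is dominated.* There is a connected set $\Lambda'\subset\Lambda\cap\operatorname{int}B$ with more than one point. To see this, take a smaller closed ball $B'$ about $z$ that does not contain $\Lambda$. By the boundary bumping theorem for compact connected sets, the component $\Lambda'$ of $z$ in $\Lambda\cap B'$ meets $\partial B'$.

By Step 1, the $0$-coordinates of the points of $\Lambda'$ fill a nondegenerate interval $I$. Choose $z'\in\Lambda'$ with $z'_0\in\operatorname{int}I$. Choose $\rho>0$ so small that the closed ball $N$ of radius $2\rho$ about $z'$ satisfies
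$$N\subset B,\qquad \{y_0:y\in N\}\subset I,\qquad\Lambda\not\subset N.$$
Every $y\in N$ shares its $0$-coordinate with a zero $y^*\in\Lambda'$. So (6) gives
$$|W_+|+|W_-|\ge|W|-|W_0|\ge\tfrac89|W|\quad\text{on }N. \tag{7}$$

*Step 3: late passages through $N$ are short.* Put $w(t)=W(\phi_t(x))$. Then $\dot w=DW(\phi_t(x))\,w$. Also $w(t)\to0$, because $W=0$ on $\Lambda$. The function $F=|w_+|-|w_-|$ is therefore locally Lipschitz and tends to $0$. For almost every $t$ with $\phi_t(x)\in N$, (7) gives
$$\dot F\ge a|w_+|+b|w_-|-\tfrac{2m}{10}|w|\ge\big(\tfrac89-\tfrac15\big)m|w|\ge\tfrac m2|w|.$$

The orbit accumulates both at $z'$ and at a point outside $N$. Hence there are arbitrarily late intervals $[t_1,t_2]$ during which it stays in $N$, starts within distance $\rho$ of $z'$, and ends on $\partial N$. For such an interval,
$$\rho\le\int_{t_1}^{t_2}|w|\,dt\le\frac2m\big(F(t_2)-F(t_1)\big).$$
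The right side tends to $0$ as $t_1\to\infty$. This is a contradiction. ∎

*Proof of Proposition 5.* Suppose (5) fails at $x\in G$. By Lemma 6, $\Lambda(x)$ contains an unstable zero. By Lemma 8, $\phi_t(x)$ converges to it. By Lemma 7, such $x$ form a null set. ∎

## 3. Proofs of Theorems 1 and 2

### Proof of Theorem 2

Set
$$\kappa=1-2\gamma>0,\qquad V=\gamma y+U,\qquad\Pi=P-\tfrac12\gamma(1-\gamma)|y|^2.$$
Since $(V\cdot\nabla)V=\gamma V+(V\cdot\nabla)U$, equation (1) gives
$$(V\cdot\nabla)V+\kappa V+\nabla\Pi=0,\qquad\operatorname{div}V=3\gamma,\qquad\operatorname{curl}V=\Omega\quad\text{on }K. \tag{8}$$
Let $W$ be a compactly supported $C^1$ field equal to $-V$ near $K$, and let $\phi_t$ be its flow. Thus $\phi_t$ follows fluid particles backward in similarity time. The Bernoulli and Kelvin identities used below are known (see [8]). We derive them to check that $C^1$ regularity suffices.

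*Step 1: $\phi_t(K)\subset K$ for $t\ge0$.* Let $\pi$ be the nearest-point projection onto $K$. The function $\delta(y)=\frac12|y-\pi y|^2$ is $C^1$, with gradient $y-\pi y$. This vector is either zero or an outward normal at $\pi y$. So (3) gives $(y-\pi y)\cdot W(\pi y)\le0$, and
$$W(y)\cdot\nabla\delta(y)\le(y-\pi y)\cdot\big(W(y)-W(\pi y)\big)\le2\|DW\|_\infty\,\delta(y).$$
By Gronwall's inequality, $\delta$ remains zero along forward orbits that start in $K$.

*Step 2: the deformation is subexponential.* Let $H=\frac12|V|^2+\Pi$. The scalar product of (8) with $V$ gives $V\cdot\nabla H=-\kappa|V|^2$ on $K$. Therefore
$$\frac d{dt}H(\phi_t(x))=\kappa\,|V(\phi_t(x))|^2\qquad(x\in K,\ t\ge0). \tag{9}$$
So $H(\phi_t(x))$ is nondecreasing and bounded, and $H$ is constant on $\Lambda(x)\subset K$. Since $\Lambda(x)$ is invariant, (9) applied to its points shows that $V=0$ on $\Lambda(x)$. Also $\operatorname{div}W=-3\gamma<0$ on $K$. Hence $K\subset G$, and Proposition 5 gives (5) for almost every $x\in K$.

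*Step 3: circulation grows exponentially.* Let $\sigma(\theta)$ be a closed $C^1$ curve in $K$, and put $Y(t,\theta)=\phi_t(\sigma(\theta))$ for $t\ge0$. By (8) and the variational equation,
$$\partial_t[V(Y)]=\kappa V(Y)+\nabla\Pi(Y),\qquad\partial_t\partial_\theta Y=-\partial_\theta[V(Y)].$$
All these derivatives exist and are continuous. It follows that
$$\partial_t\big(V(Y)\cdot\partial_\theta Y\big)=\kappa\,V(Y)\cdot\partial_\theta Y+\partial_\theta\big(\Pi(Y)-\tfrac12|V(Y)|^2\big).$$
Integrating in $\theta$ and solving the resulting differential equation gives
$$\oint_{\phi_t\circ\sigma}V\cdot dy=e^{\kappa t}\oint_\sigma V\cdot dy. \tag{10}$$

*Step 4: comparison of the rates.* Fix $x\in\operatorname{int}K$, $t\ge0$ and orthonormal vectors $e,e'$. Let $\sigma$ bound a small disc centred at $x$ and parallel to $e$ and $e'$. Apply Stokes' theorem to both sides of (10). It holds for a $C^1$ field and a $C^1$ parametrized disc, by smooth approximation in $C^1$. Divide by the area of the disc and let its radius tend to zero. This gives
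$$\Omega(\phi_t(x))\cdot\big(D\phi_t(x)e\times D\phi_t(x)e'\big)=e^{\kappa t}\,\Omega(x)\cdot(e\times e').$$
Since $e\times e'$ is an arbitrary unit vector,
$$|\Omega(x)|\le e^{-\kappa t}\,\|D\phi_t(x)\|^2\,\max_K|\Omega|.$$
By Step 2, the right side tends to zero as $t\to\infty$ for almost every $x$. Since $\Omega$ is continuous and $K$ is the closure of its interior, $\Omega=0$ on $K$. ∎

### Proof of Theorem 1

By (2) there are radii $R_k\to\infty$ and numbers $\varepsilon_k\to0$, with $\varepsilon_k<\gamma$, such that $|U|\le\varepsilon_kR_k$ on $D\cap\{|y|=R_k\}$.

Suppose first that $D=\mathbb R^3$. The balls $\{|y|\le R_k\}$ satisfy (3), so $\Omega\equiv0$ by Theorem 2. Since also $\operatorname{div}U=0$, the field $U$ is harmonic. By the maximum principle and the interior gradient estimate, $|\nabla U(y)|\le C\varepsilon_k$ for $|y|\le R_k/2$. Letting $k\to\infty$ shows that $U$ is constant.

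In the half-space, $V_3=0$ on $\{y_3=0\}$. At a point $y$ on the rim of the half-ball $D\cap\{|y|\le R_k\}$, every outward normal is a nonnegative combination of $y$ and $-e_3$. So the half-balls satisfy (3), and $\Omega=0$ on $D$.

Extend $U|_D$ across the plane, with $U_1,U_2$ even and $U_3$ odd in $y_3$. The extension is locally Lipschitz, and its curl and divergence vanish almost everywhere. It is therefore harmonic, and we conclude as before. ∎

## 4. Proofs of the corollaries

### Proof of Corollary 3

For $\gamma<1/2$, Theorem 1 shows that $U$ is constant, hence zero. The case $\gamma\ge1/2$ is due to Chae and Shvydkoy [5]. We include the short argument because we have made no assumption on the pressure.

Let $P_0=\mathcal R_i\mathcal R_j(U_iU_j)\in L^{3/2}$, where the $\mathcal R_i$ are the Riesz transforms. Taking the divergence of (1) shows that $P-P_0$ is harmonic. Moreover,
$$\nabla(P-P_0)=-(1-\gamma)U-\gamma(y\cdot\nabla)U-\operatorname{div}(U\otimes U)-\nabla P_0.$$
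Test this against $R^{-3}\eta((y-\bar y)/R)$, where $\eta\in C_c^\infty$ is radial with integral one. The left side gives $\nabla(P-P_0)(\bar y)$. After integration by parts, Hölder's inequality shows that the right side is $O(1/R)$. So $P-P_0$ is constant, and we may assume $P\in L^{3/2}$.

The scalar product of (1) with $2U$ gives
$$\operatorname{div}\big(|U|^2(\gamma y+U)+2PU\big)=(5\gamma-2)|U|^2.$$
Take $\chi\in C_c^\infty$ with $0\le\chi\le1$ and $\chi=1$ near $0$. Set
$$E(R)=\int|U|^2\chi(y/R)\,dy,\qquad \mu=5-2/\gamma\ge1.$$
Testing the last identity against $\chi(y/R)$ gives
$$|RE'(R)-\mu E(R)|\le\frac CR\int\big(|U|^3+|P||U|\big)\,dy\le\frac{C'}R.$$
Thus $|(R^{-\mu}E)'|\le C'R^{-\mu-2}$.

For every fixed $L$, Hölder's inequality gives $E(R)\le\int_{|y|\le L}|U|^2+CR\|U\|_{L^3(|y|>L)}^2$. Hence $E(R)=o(R)$, and $R^{-\mu}E(R)\to0$. Integrating from $R$ to $\infty$ yields $E(R)\le C'/R$. Letting $R\to\infty$ gives $U=0$.

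Finally, suppose $U\in L^2$ and $\Omega\in L^\infty$. Interior estimates on unit balls for $-\Delta U=\operatorname{curl}\Omega$ show that $U$ is bounded. So $U\in L^3$ and (2) holds. ∎

### Proof of Corollary 4

For $\tau<0$ put
$$u^\lambda(y,\tau)=\frac\lambda{\ell(\lambda)}\,u\big(\ell(\lambda)y,\lambda\tau\big).$$
This solves the same equations with viscosity $\nu\lambda/\ell(\lambda)^2$ and with a force bounded by $\|f\|_\infty\lambda^2/\ell(\lambda)$. By (4), $\ell(\lambda)=\lambda^{\gamma+o(1)}$. Since $0<\gamma<1/2$, the viscosity and the force tend to zero as $\lambda\downarrow0$, and the domains exhaust $\mathbb R^3\times(-\infty,0)$.

With $\theta=-\tau$ and $r=\ell(\lambda\theta)/\ell(\lambda)$, we have
$$u^\lambda(y,\tau)=\frac r\theta\,U_{\lambda\theta}(y/r)\longrightarrow\theta^{\gamma-1}U(y/\theta^\gamma).$$
The convergence is in $L^2_{\rm loc}(\mathbb R^3)$, locally uniformly in $\theta>0$. We may therefore pass to the limit in the weak formulation with compactly supported divergence-free test fields. The limit is a divergence-free $C^1$ weak solution of the Euler equations.

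Evaluating at $\tau=-1$, we find that the continuous field $(1-\gamma)U+((\gamma y+U)\cdot\nabla)U$ annihilates all divergence-free test fields. It therefore equals $-\nabla P$ for some $P\in C^1$. So $U$ is a profile, and Theorem 1 applies. ∎

## 5. Discrete self-similarity and other dimensions

Discretely self-similar solutions in $\mathbb R^n$ have the form $u=(-t)^{\gamma-1}U\big(x/(-t)^\gamma,-\log(-t)\big)$. Here $U(y,s)$ has some period $S>0$ in $s$ and solves
$$\partial_sU+(1-\gamma)U+(V\cdot\nabla)U+\nabla P=0,\qquad\operatorname{div}U=0,\qquad V=\gamma y+U. \tag{11}$$
Let $\Phi$ be the map that follows the solutions of $dY/ds=V(Y,s)$ from $s=0$ back to $s=-S$.

For smooth profiles, the deformation can be bounded by topological entropy instead of by Proposition 5. This idea comes from fast dynamo theory; see Finn and Ott [11] and Klapper and Young [13]. We use two published theorems.

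* **Yomdin's theorem** [18]. If $g$ is a $C^\infty$ self-map of a closed Riemannian manifold and $\sigma$ is a $C^\infty$ curve defined on a compact interval, then $\limsup_{k\to\infty}k^{-1}\log\operatorname{length}(g^k\circ\sigma)\le h_{\rm top}(g)$.
* **The variational principle** [17]. For a continuous self-map of a compact metric space, $h_{\rm top}$ is the supremum of the entropies of the ergodic invariant probability measures.

**Theorem 9.** *Let $n\ge2$ and $0<\gamma<1/2$. Let $(U,P)$ be a $C^\infty$ solution of (11) on $\mathbb R^n\times\mathbb R$, with $U$ of period $S$ in $s$ and $\sup_s|U(y,s)|=o(|y|)$ as $|y|\to\infty$.*

*(a) Either $U$ is independent of $y$, or $h_{\rm top}(\Phi|_K)\ge(1-2\gamma)S$ for every sufficiently large closed ball $K$ centred at $0$.*

*(b) If $U$ is independent of $s$, then $U$ is constant.*

*Proof.* (a) Since $V$ grows at most linearly, its trajectories exist for all $s$. With $\kappa$ and $\Pi$ as in Section 3, we have $(\partial_s+V\cdot\nabla)V=-\kappa V-\nabla\Pi$. The computation leading to (10) shows that $e^{\kappa s}$ times the circulation of $V(\cdot,s)$ around a transported loop is independent of $s$.

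If all circulations vanish at $s=0$, they vanish for every $s$. Then $U(\cdot,s)$ is curl-free, divergence-free and sublinear, hence independent of $y$.

Otherwise, fix a smooth loop $\sigma$ with circulation $\Gamma\ne0$ at $s=0$. Let $K=\{|y|\le R\}$ contain $\sigma$, with $R$ so large that $V\cdot y\ge\frac\gamma2|y|^2$ for $|y|\ge R$. Then $\Phi(K)\subset K$, and periodicity gives
$$e^{\kappa kS}|\Gamma|=\Big|\oint_{\Phi^k\circ\sigma}V(y,0)\cdot dy\Big|\le\max_K|V(\cdot,0)|\ \operatorname{length}(\Phi^k\circ\sigma). \tag{12}$$

Replace $V$ by $\gamma y+\chi U$, where $\chi\in C_c^\infty(\mathbb R^n)$, $0\le\chi\le1$, and $\chi=1$ on $K$. The inequality $V\cdot y\ge\frac\gamma2|y|^2$ for $|y|\ge R$ persists. The new period map $g$ equals $\Phi$ on $K$ and equals $y\mapsto e^{-\gamma S}y$ near infinity. It therefore extends to a $C^\infty$ diffeomorphism of the sphere $\mathbb R^n\cup\{\infty\}$.

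Every $g$-orbit in $\mathbb R^n$ eventually enters $K$ and stays there. So every ergodic invariant measure is carried by $K$ or by the fixed point $\infty$. The variational principle gives $h_{\rm top}(g)=h_{\rm top}(\Phi|_K)$. By (12) and Yomdin's theorem, this number is at least $\kappa S$.

(b) We may take $P$ independent of $s$. Identity (9) holds in every dimension, and shows that every recurrent point of $\Phi|_K$ is a zero of $V$. By Poincaré recurrence, every invariant probability measure is carried by fixed points of $\Phi$, so it has zero entropy. Thus $h_{\rm top}(\Phi|_K)=0$, and (a) shows that $U$ is constant. ∎

**Scope.** We do not decide whether nontrivial sublinear profiles on $\mathbb R^3$ exist at $\gamma=1/2$; the example after Theorem 2 grows linearly. Theorem 9 forces discretely self-similar solutions with $\gamma<1/2$ to have chaotic particle paths, but does not exclude them. Corollary 4 excludes nonconstant limiting profiles and is not a general regularity theorem.
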